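\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\hg{\widehat{\mathfrak{g}}}
\def\BC{\mathbb{C}}
\def\BQ{\mathbb{Q}}
\def\BR{\mathbb{R}}
\def\BZ{\mathbb{Z}}
\def\CA{\mathcal{A}}
\def\CB{\mathcal{B}}
\def\CE{\mathcal{E}}
\def\CF{\mathcal{F}}
\def\CH{\mathcal{H}}
\def\CK{\mathcal{K}}
\def\CN{\mathcal{N}}
\def\CP{\mathcal{P}}
\def\CR{\mathcal{R}}
\def\CS{\mathcal{S}}
\def\CX{\mathcal{X}}
\def\UU{\mathbf{U}}
\def\La{\Lambda}
\def\hV{\widehat{V}}
\def\oW{\bar{W}}
\def\oPhi{\bar{\Phi}}
\def\cR{\check{R}}
\def\Tr{\operatorname{Tr}}
\def\End{\operatorname{End}}

\begin{document}

\title[QUANTUM AFFINE SPIN CHAINS]{Ground states and the mass gap of quantum affine spin chains}
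\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that highest weight modules give ground states of integrable spin chains, as conjectured by the Kyoto school, for every perfect Kirillov--Reshetikhin module of a twisted or untwisted quantum affine algebra and every $0<q<1$. This justifies Baxter's corner transfer matrix method and the Jimbo--Miwa trace formula for these states. We also prove that they have a mass gap for all such $q$, with an explicit lower bound.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $\hg$ be an affine Kac--Moody algebra, twisted or not, and let $\UU$ be its quantum group. Through its $R$-matrix, a Kirillov--Reshetikhin module $W$ of $\UU$ defines a quantum spin chain. Much of the representation theory of $\UU$ was developed in order to solve these chains. Negu\c{t} and Wang list the twisted models among the intended applications of their folding theorem for $q$-characters \cite{NW}.

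\medskip

\noindent In 1992, Davies, Foda, Jimbo, Miwa and Nakayashiki \cite{DFJMN} proposed to solve such chains directly on the infinite line. Following Baxter's corner transfer matrix method \cite{Ba}, they identified the half-infinite tensor product $\cdots \otimes W \otimes W$ with an integrable highest weight module $V(\La)$. At $q=0$, this is the path realization of crystals \cite{KMN}. For $q \neq 0$ it has remained a working hypothesis, from which many exact formulas for spectra and correlation functions were derived \cite{IIJMNT, JM}.

\medskip

\noindent We prove this hypothesis, in the precise form stated below, for all affine types and all $0<q<1$. We then show that the resulting ground states have a mass gap.

\subsection{Spin chains}

Fix $q = e^{-\gamma} \in (0,1)$ and an integer $\ell \geq 1$. Let $W = W^{r,c_r\ell}$ be a \emph{perfect} Kirillov--Reshetikhin module (Definition~\ref{def:perfect}). All the modules $W^{r,c_r\ell}$ are expected to be perfect \cite{HKOTT}. This is a theorem in all nonexceptional types \cite{FOS, OS}, and every exceptional type has perfect modules \cite{BFKL}.

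\medskip

\noindent The module $W$ is a Hilbert space. Let $\cR(\zeta) : W_\zeta \otimes W \rightarrow W \otimes W_\zeta$ be the $R$-matrix that fixes the vector of top weight, with the spectral parameter of Subsection~\ref{sub:conventions}. The chain has the formal Hamiltonian
\[
\sum_{n \in \BZ} h_{n,n+1}, \qquad h = -\cR'(1) = h^*.
\]
Its observables form the $C^*$-algebra $\CA = \bigotimes_{n \in \BZ} \End(W)$, and we write $\CA_{\leq 0}$ for the subalgebra of the sites $n \leq 0$. On local observables we have the derivation
\[
\partial A = i \sum_n [h_{n,n+1},A],
\]
which generates the time evolution $\alpha_t$ of $\CA$. A \emph{ground state} is an $\alpha_t$-invariant state such that the generator $H$ of $\alpha_t$ in its GNS representation, normalized to kill the cyclic vector, is nonnegative \cite{BR}.

\medskip

\noindent Let $P_\ell$ be the finite set of dominant integral weights of level $\ell$, modulo the null root $\delta$. For $\La \in P_\ell$, let $\CH_\La$ be the Hilbert completion of $V(\La)$. Let $D$ act on the weight $\La - \beta$ by $(\rho,\beta)$, where $\rho$ is the Weyl vector. We formulate the proposal of \cite{DFJMN, IIJMNT, JM} as follows.

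\begin{conjecture}
\label{conj:main}
There is a permutation $\La \mapsto \La^+$ of $P_\ell$ with these properties.
\begin{enumerate}[label=\emph{(\alph*)},leftmargin=*]
\item There is a vertex operator that extends to a unitary map $\CH_\La \rightarrow \CH_{\La^+} \otimes W$. The action of $\CA_{\leq 0}$ on $\CH_\La$ obtained by iterating these maps is irreducible.

\item The operator $D$ is Baxter's corner Hamiltonian: for all local $A \in \CA_{\leq 0}$,
\[
[D,A] = \sum_{n \geq 1} n\,[h_{-n,1-n},A].
\]

\item The chain has a pure periodic ground state $\omega_\La$ such that
\begin{equation}
\label{eqn:trace}
\omega_\La(A) = \frac {\Tr_{\CH_\La}(q^{2D}A)}{\Tr_{\CH_\La}(q^{2D})} \qquad \text{for all } A \in \CA_{\leq 0}.
\end{equation}
Its GNS space is $\CH_\La \otimes \CH_\La^*$, and distinct weights give distinct states.
\end{enumerate}
\end{conjecture}

\noindent Formula \eqref{eqn:trace} is the Jimbo--Miwa formula for correlation functions. It also says that the entanglement spectrum of a half-line is a specialized character of $V(\La)$.

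\subsection{The theorems}

Let $h^\vee$ be the dual Coxeter number and $k = (\rho,\delta)$, with the invariant form normalized as in Subsection~\ref{sub:conventions}.

\begin{theorem}
\label{thm:main}
Conjecture~\ref{conj:main} holds for every perfect module $W$ of every affine type, and every $0<q<1$.
\end{theorem}

\begin{theorem}
\label{thm:gap}
In the GNS representation of $\omega_\La$, the kernel of $H$ is one-dimensional, and the rest of its spectrum is bounded below by
\begin{equation}
\label{eqn:gap}
\frac {2\pi}{\gamma} \cdot \frac {\sin \left(\frac {\pi}{c_r h^\vee}\right)}{1+\cosh \left(\frac {\pi^2}{k\gamma}\right)} > 0.
\end{equation}
\end{theorem}

\noindent We can say more when $\hg$ is simply-laced or twisted. It then has type $X_N^{(m)}$, for a Dynkin diagram $X_N$ of type ADE with an automorphism $\sigma$ of order $m$. Identify $r$ with one of the nodes of $X_N$ above it. Let $\widetilde{C}(x)$ be the inverse of the quantum Cartan matrix $x+x^{-1}-(\text{adjacency matrix of }X_N)$, and put
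\[
p = q^{k/h^\vee}, \qquad E_j(\theta) = k \sum_{n \in \BZ} \widetilde{C}_{rj}(p^n)\, e^{in\theta}.
\]
These functions are the particle energies predicted by the Bethe ansatz, cf.\ \cite{dV}.

\begin{theorem}
\label{thm:particles}
Let $\hg$ be simply-laced or twisted, and assume that $W^{j,\ell}$ is perfect for all $j$ (as holds in nonexceptional types). Then the spectral measure of $H$ is concentrated on the finite sums
\[
E_{j_1}(\theta_1) + \dots + E_{j_n}(\theta_n), \qquad j_a \in X_N, \quad \theta_a \in \BR/2\pi\BZ.
\]
The multiset of pairs $(j_a,\theta_a)$ is invariant under $(j,\theta) \mapsto (\sigma(j),\theta+\frac {2\pi}m)$, for a suitable choice of the generator $\sigma$.
\end{theorem}

\subsection{Main example: the XXZ chain}

For $\hg = \widehat{\mathfrak{sl}}_2$ and $\ell=1$, we have
\[
h = \frac {\sigma^x \otimes \sigma^x + \sigma^y \otimes \sigma^y + \cosh \gamma \, (\sigma^z \otimes \sigma^z - 1)}{2 \sinh \gamma}
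\]
in terms of Pauli matrices. We obtain two gapped ground states of the antiferromagnetic XXZ chain for every anisotropy $\cosh \gamma > 1$. Our proof shows that every excitation contains at least two particles, each of energy $\sum_n e^{in\theta}/\cosh n\gamma$. The gap is therefore at least $2\sum_n (-1)^n/\cosh n\gamma$, as predicted by the Bethe ansatz \cite{dCG}.

\subsection{Earlier work and further directions}

For the XXZ chain, the integrals that result from \eqref{eqn:trace} were rederived from the Bethe ansatz in \cite{KMT}, and the condensation of Bethe roots used there was proved in \cite{Ko}. N\'eel order was proved in \cite{ADW}, and long products of vertex operators were studied in \cite{E}. We know of no earlier proof of Theorem~\ref{thm:main} or \ref{thm:gap} on the whole interval $0<q<1$, for any $W$.

\medskip

\noindent Our formulas for the vacuum and the transfer matrix are those of \cite{DFJMN, IIJMNT, JM}, where the inversion relations \eqref{eqn:cuntz} appear for $\widehat{\mathfrak{sl}}_2$ as identities of matrix coefficients. We read them in Hilbert space, as in the theory of finitely correlated states \cite{BJKW, FNW}. The role of $D$ as a Lorentz boost goes back to \cite{Th}, and our use of analyticity was suggested by the modular theory of \cite{Bo}. The new point is that the eigenvalues of the transfer matrix are Blaschke products of an annulus. Their zeros stay away from its boundary because certain tensor products of fundamental modules are simple. In twisted types, we obtain this simplicity from \cite{NW}.

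\medskip

\noindent We leave the following questions open:
\begin{itemize}[leftmargin=*]
\item whether every periodic ground state is a mixture of the $\omega_\La$;
\item which sums in Theorem~\ref{thm:particles} occur, and with what multiplicities;
\item what happens for modules that are not perfect.
\end{itemize}

\subsection{Plan of the paper}

\begin{itemize}[leftmargin=*]
\item In Section~\ref{sec:algebra}, we collect the representation theory that we need.
\item In Section~\ref{sec:vertex}, we prove that vertex operators are unitary.
\item In Section~\ref{sec:chain}, we build the space of states and prove the three theorems.
\item In the Appendix, we derive the quantum Knizhnik--Zamolodchikov equation in our conventions.
\end{itemize}

\section{Quantum affine algebras}
\label{sec:algebra}

\noindent This Section contains the algebraic input of the paper.
\begin{itemize}[leftmargin=*]
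\item In Subsections~\ref{sub:conventions}--\ref{sub:perfect}, we recall vertex operators and perfect modules.
\item In Subsection~\ref{sub:R}, we find a disc on which the universal $R$-matrix converges.
\end{itemize}

\subsection{Conventions}
\label{sub:conventions}

Normalize the invariant form so that the $d_i = \frac 12(\alpha_i,\alpha_i)$ are coprime integers. Then $(\rho,\alpha_i) = d_i$, and $(\La,\delta) = k\ell/h^\vee$ for $\La \in P_\ell$. Put $q_i = q^{d_i}$. The algebra $\UU$ has generators $e_i,f_i,t_i^{\pm 1}$ indexed by the affine Dynkin diagram, and $t_i$ acts on the weight $\mu$ by $q^{(\alpha_i,\mu)}$. We use the compatible structures
\[
\Delta(e_i) = e_i \otimes t_i^{-1} + 1 \otimes e_i, \qquad \Delta(f_i) = f_i \otimes 1 + t_i \otimes f_i,
\]
\[
e_i^* = q_i^{-1}t_i^{-1}f_i, \qquad f_i^* = q_i^{-1}t_ie_i, \qquad t_i^* = t_i.
\]
A module is \emph{unitary} if it has an inner product for which $*$ is the adjoint.

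\medskip

\noindent Let $M$ be a finite-dimensional module. In the twist $M_\zeta$, the generators $e_i$ and $f_i$ act as $\zeta^{d_i}e_i$ and $\zeta^{-d_i}f_i$. Up to isomorphism, $M_\zeta$ only depends on $\zeta^k$. The dual $M^\dagger$ with respect to $*$ satisfies
\[
(M \otimes N)^\dagger = M^\dagger \otimes N^\dagger, \qquad (M_\zeta)^\dagger = (M^\dagger)_{1/\bar{\zeta}}.
\]
Let $M^\vee$ be the dual with respect to the antipode $S$, and call $\bar{M} = (M^\vee)_q$ the \emph{conjugate} of $M$. Since $S^2(e_i) = q_i^{-2}e_i$, conjugating twice gives back $M$. If $M$ is unitary, the formulas $S(e_i) = -e_it_i$ and $S(f_i) = -t_i^{-1}f_i$ show that $\bar{M}$ is unitary for the dual inner product.

\medskip

\noindent As $q$ is not a root of unity, there is a universal $R$-matrix \cite{Da}
\[
\CR = \Big(1 + \sum_{\beta > 0} \Theta_\beta\Big) q^{-(\cdot,\cdot)}, \qquad \CR \Delta = \Delta^{\text{op}} \CR.
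\]
Here $\Theta_\beta \in \UU^{\geq 0} \otimes \UU^{\leq 0}$ has weight $(\beta,-\beta)$, and $\Theta_{\alpha_i}$ equals $e_i \otimes f_i$ up to an invertible Cartan factor.

\subsection{Vertex operators}
\label{sub:vertex}

For all $0<q<1$, the simple module $V(\La)$ has the Weyl--Kac character, so its contravariant form varies continuously without degenerating. The form is positive for small $q$ by the theory of crystal bases. Hence $V(\La)$ is unitary. Let $v_\La$ be a highest weight vector of norm $1$, let $P_n$ be the projection on the eigenspace $D=n$, and let $\hV(\La)$ be the product of these eigenspaces. We have $\Tr x^D < \infty$ for $0<x<1$.

\medskip

\noindent A \emph{vertex operator} is a homomorphism $\Phi : V(\La) \rightarrow \hV(\La') \otimes M$, with $\La,\La' \in P_\ell$. By \cite{DJO}, taking the \emph{leading term} $\langle v_{\La'}|\Phi|v_\La\rangle$ identifies the space of vertex operators with
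\[
\CN^\La_{\La'}(M) = \Big\{ u \in M \text{ of weight } \La-\La' \ \Big| \ e_i^{\langle \alpha_i^\vee,\La'\rangle+1}u = 0 \text{ for all } i \Big\}.
\]
By $\mathfrak{sl}_2$ theory, one may impose $f_i^{\langle \alpha_i^\vee,\La\rangle+1}u = 0$ instead. Every matrix coefficient $\langle v'|\Phi|v\rangle$ is obtained from the leading term by applying an element of $\UU$ that only depends on $v$ and $v'$. The operator
\[
\Phi(\zeta) = (\zeta^D \otimes 1)\, \Phi \, \zeta^{-D}
\]
is a vertex operator for $M_\zeta$. If $M$ is unitary, write $\Phi = \sum_w \Phi_w \otimes w$ in an orthonormal basis. Then $\sum_w \Phi_w^* \otimes w^*$ is a vertex operator for $M^\vee$, and so
\begin{equation}
\label{eqn:conjugate}
\oPhi = \sum_w q^D \Phi_w^* q^{-D} \otimes w^*
\end{equation}
is one for $\bar{M}$. In particular, $\dim \CN^\La_{\La'}(M) = \dim \CN_\La^{\La'}(\bar{M})$.

\subsection{Perfect modules}
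\label{sub:perfect}

For a node $r \neq 0$, let $c_r = \max(1,a_r/a_r^\vee)$ in terms of the Kac labels, and let
\[
\eta = q^{1/(c_rh^\vee)}.
\]
Let $V = W^{r,1}$ be Kashiwara's fundamental module, which has a global basis and a connected crystal \cite{Ka}. The Kirillov--Reshetikhin module $W^{r,s}$ is the submodule of
\begin{equation}
\label{eqn:fusion}
V_{\eta^{1-s}} \otimes V_{\eta^{3-s}} \otimes \dots \otimes V_{\eta^{s-1}}
\end{equation}
generated by the vector $w_0$ of top weight. Each of these twists is isomorphic to a rescaling of $e_0$ and $f_0$ by integer powers of $q$. The module $W^{r,s}$ is simple, is defined over $\BQ(q)$, and has a $*$-invariant form with $(w_0,w_0)=1$, see \cite{OS} or \cite[Section 2.5]{NS}.

\begin{definition}
\label{def:perfect}
We call $W^{r,c_r\ell}$ \emph{perfect} if, over $\BQ(q)$, it has a crystal pseudobase whose crystal is perfect of level $\ell$ in the sense of \cite{KMN}.
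\end{definition}

\noindent We only use three properties of such a crystal. It is connected. Every $\varepsilon(b)$ has level at least $\ell$. Both $\varepsilon$ and $\varphi$ map the set where this level equals $\ell$ bijectively to $P_\ell$.

\begin{lemma}
\label{lem:perfect}
The modules $W^{r,1}$ and the perfect modules are unitary for all $0<q<1$. If $W$ is perfect and $q$ is transcendental, then every row and every column of the matrix $(\dim \CN^\La_{\La'}(W))_{\La,\La'}$ has sum at most $1$.
\end{lemma}

\begin{proof}
Let $\mathcal{L}$ be the crystal lattice. The lowest order term of the form is a nonzero form on $\mathcal{L}/q\mathcal{L}$, for which $\tilde{e}_i$ and $\tilde{f}_i$ are adjoint. The crystal is connected and the top weight space is a line. Hence the crystal is orthogonal, and all its elements have the norm of $w_0$. So the form is positive for small $q$.

Now take the $\BQ[q^{\pm 1}]$-lattice generated from $w_0$ by divided powers. Its specialization at any $q \in (0,1)$ has the simple Kirillov--Reshetikhin module as a quotient. The dimension of the latter does not depend on $q$ \cite{H1, H2, Na}, so the specialization is simple. The form thus never degenerates, and it stays positive.

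Over $\BQ(q)$, the reduction of $\CN^\La_{\La'}(W) \cap \mathcal{L}$ modulo $q$ lies in the span of the $b$ of weight $\La-\La'$ with $\varepsilon_i(b) \leq \langle \alpha_i^\vee,\La'\rangle$ for all $i$. Such a $b$ has $\varepsilon(b) = \La'$ and $\varphi(b) = \La$. This gives the second claim.
\end{proof}

\subsection{Convergence of the $R$-matrix}
\label{sub:R}

Let $\CP$ consist of the perfect modules of level $\ell$ and their conjugates. For $M \in \CP$, let $\eta_M$ be the corresponding number $\eta$. Put
\[
\kappa = q^{2+2\ell/h^\vee}, \qquad \beta_{MN} = (q\,\eta_M\eta_N)^{-1}.
\]
Let $R_{MN}(\zeta)$ be the action of $\CR_{21}$ on $M \otimes N_\zeta$. It is a power series in $\zeta$ with invertible constant term. Wherever it converges, it gives a homomorphism $N_\zeta \otimes M \rightarrow M \otimes N_\zeta$.

\begin{proposition}
\label{prop:R}
For $M,N \in \CP$, the series $R_{MN}(\zeta)$ converges to an invertible operator for $|\zeta| < \kappa \beta_{MN}$. Its sum is jointly continuous in $\zeta$ and $q$.
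\end{proposition}

\begin{proof}
Let $V$ and $V'$ be among the $W^{j,1}$ and their conjugates. We first show that
\begin{equation}
\label{eqn:simple}
V \otimes V'_\zeta \text{ is simple for } 0<|\zeta|<q.
\end{equation}
In untwisted types, a product $L(Y_{i,a}) \otimes L(Y_{j,b})$ of fundamental modules is simple unless $q^k \leq |a/b| \leq q^{-k}$ \cite[Section 6]{FM}. In twisted types, \cite[Theorem 1.4 and Corollary 4.8]{NW} state that folding takes the $q$-character of a simple module with acceptable highest loop weight to that of a simple module. A product of two twisted fundamental loop weights is the folding of an acceptable $Y_{i,a}Y_{j,b}$, so the same bound holds. Thus the $\zeta$ for which $V \otimes V'_\zeta$ is reducible lie in a closed annulus whose radii have ratio $q^{-2}$. Applying $\dagger$ shows that this set is stable under $\zeta \mapsto 1/\bar{\zeta}$, and \eqref{eqn:simple} follows.

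Next we use crossing symmetry, as in \cite{EM}. The identity $(S \otimes 1)\CR = \CR^{-1}$ gives
\begin{equation}
\label{eqn:crossing}
R_{V\bar{V}'}(\zeta) = \Big(R_{VV'}(q\zeta)^{-1}\Big)^{t},
\end{equation}
where $t$ is transposition in the second factor. Let $a(\zeta)$ be the eigenvalue of $R_{VV'}(\zeta)$ on the top weight. By \eqref{eqn:simple}, the matrix $R_{VV'}/a$ is rational in $\zeta$ and $q$. Applying \eqref{eqn:crossing} twice gives $a(\zeta) = b(\zeta)a(q^2\zeta)$, with $b$ rational and $b(0)=1$. The Taylor coefficients in $\zeta$ of these rational functions are regular at any $q_0 \in (0,1)$, so the functions are regular at $(0,q_0)$. Hence $a(\zeta) = a(0)\prod_{n \geq 0} b(q^{2n}\zeta)$ and $R_{VV'}(\zeta)^{\pm 1}$ converge uniformly near this point.

Suppose all the $R_{VV'}$ are holomorphic and invertible for $|\zeta|<x$. By \eqref{eqn:crossing}, they are holomorphic and nonzero for $|\zeta|<x/q$. By \eqref{eqn:simple}, they are invertible for $|\zeta|<\min(x/q,q)$. After finitely many such steps, each of which preserves joint continuity, we reach the disc $|\zeta|<q$.

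Finally, $M$ and $N$ are subquotients of products as in \eqref{eqn:fusion}, with $\eta^s = q^{\ell/h^\vee}$. So $R_{MN}(\zeta)$ is induced by a product of operators $R_{VV'}(x\zeta)$ with $0<x \leq \eta_M\eta_N q^{-2\ell/h^\vee}$. If $|\zeta|<\kappa\beta_{MN}$, all these arguments have modulus less than $q$.
\end{proof}

\section{Unitary vertex operators}
\label{sec:vertex}

\noindent We now turn vertex operators into maps of Hilbert spaces.
\begin{itemize}[leftmargin=*]
\item In Subsections~\ref{sub:two point}--\ref{sub:exchange}, we prove their convergence, their unitarity and their exchange relation.
\item In Subsection~\ref{sub:schur}, we show that only scalars commute with them.
\end{itemize}

\subsection{Two-point functions}
\label{sub:two point}

Consider vertex operators
\[
\Phi^1 : V(\La_1) \rightarrow \hV(\La') \otimes M, \qquad \Phi^2 : V(\La) \rightarrow \hV(\La_1) \otimes N.
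\]
The matrix coefficients of $\Phi^1\Phi^2(\zeta)$ are formal Laurent series in $\zeta$. In this formal sense, the composition is a vertex operator for $M \otimes N_\zeta$. Let $\Psi(\zeta) \in (M \otimes N)[[\zeta]]$ be its leading term.

\begin{lemma}
\label{lem:kz}
Let $M$ and $N$ be finite-dimensional modules.
\begin{enumerate}[label=\emph{(\alph*)},leftmargin=*]
\item We have $\CN^\La_{\La'}(M \otimes N) \cong \CN^\La_{\La'}(N_\kappa \otimes M)$.
\item We have $\Psi(\kappa\zeta) = R_{MN}(\kappa\zeta)(1 \otimes g)\Psi(\zeta)$, where $g$ acts on each weight space of $N$ by a fixed power of $q$.
\end{enumerate}
\end{lemma}

\noindent Part (b) is the quantum Knizhnik--Zamolodchikov equation of \cite{FR}. We prove both parts in the Appendix.

\begin{proposition}
\label{prop:two point}
Let $M,N \in \CP$ and $0<|\zeta|<\beta_{MN}$.
\begin{enumerate}[label=\emph{(\alph*)},leftmargin=*]
\item The matrix coefficients of $\Phi^1\Phi^2(\zeta)$ converge, and define a vertex operator. They are continuous in $q$ if the leading terms of $\Phi^1$ and $\Phi^2$ are.
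\item We have $\dim \CN^\La_{\La'}(M \otimes N_\zeta) \leq \sum_{\La_1} \dim \CN^{\La_1}_{\La'}(M) \cdot \dim \CN^\La_{\La_1}(N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) It suffices to treat $\Psi = \sum_n \Psi_n\zeta^n$. By Lemma~\ref{lem:kz} and Proposition~\ref{prop:R}, we have $\Psi(\zeta) = A(\zeta)\Psi(\kappa\zeta)$ with $A$ holomorphic for $|\zeta|<\beta_{MN}$. Fix $0<x<\beta_{MN}$, and put
\[
y_n = \|\Psi_n\|x^n, \qquad s_n = \sum_{j \leq n} \kappa^jy_j.
\]
Cauchy's estimate gives $y_n \leq Cs_n$. Hence $s_n \leq (1-C\kappa^n)^{-1}s_{n-1}$ for large $n$, so $s_n$ and $y_n$ are bounded. These bounds are locally uniform in $q$.

(b) The same two results give
\[
\CN^\La_{\La'}(M \otimes N_\zeta) \cong \CN^\La_{\La'}(N_{\kappa\zeta} \otimes M) \cong \CN^\La_{\La'}(M \otimes N_{\kappa\zeta}).
\]
The dimension is thus the same at infinitely many points $\kappa^n\zeta$, so it equals the dimension over the field $\BC(\zeta)$. Choose a basis over this field made of polynomial vectors with linearly independent constant terms. At $\zeta = 0$, the operators $e_i$ and $\zeta^{d_i}f_i$ become $e_i \otimes t_i^{-1}$ and $t_i \otimes f_i$. The constant terms are therefore killed by
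\[
e_i^{\langle \alpha_i^\vee,\La'\rangle+1} \otimes 1 \qquad \text{and} \qquad 1 \otimes f_i^{\langle \alpha_i^\vee,\La\rangle+1},
\]
so they lie in $\bigoplus_{\La_1} \CN^{\La_1}_{\La'}(M) \otimes \CN^\La_{\La_1}(N)$.
\end{proof}

\subsection{Unitarity}

From now on, $W$ is perfect and $\eta = \eta_W$.

\begin{theorem}
\label{thm:unitary}
There is a permutation $\La \mapsto \La^+$ of $P_\ell$ such that $\dim \CN^\La_{\La'}(W) = \delta_{\La',\La^+}$. After rescaling, the corresponding vertex operators and their conjugates extend to unitary maps
\[
\Phi : \CH_\La \xrightarrow{\sim} \CH_{\La^+} \otimes W, \qquad \oPhi : \CH_{\La^+} \xrightarrow{\sim} \CH_\La \otimes \oW.
\]
Moreover, for $v \in V(\La)$ we have
\begin{equation}
\label{eqn:decay}
\sum_n x^{2n} \|P_n\Phi_wv\|^2 < \infty \qquad \text{whenever } 0<x<(q\eta)^{-1}.
\end{equation}
\end{theorem}

\begin{proof}
Let $\Phi$ be any nonzero vertex operator for $W$. If $v$ has degree $j$, then
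\[
\langle v|\oPhi_w\Phi_w(\zeta)|v\rangle = \sum_n (\zeta/q)^{n-j}\|P_n\Phi_wv\|^2.
\]
So \eqref{eqn:decay} follows from Proposition~\ref{prop:two point}(a). Now set $\zeta = q$ and use the evaluation map $W^\vee \otimes W \rightarrow \BC$. We find that $\Phi^*\Phi$ is a vertex operator for the trivial module, hence a scalar. Thus $\Phi$ is a multiple of an isometry. The same holds for $\oPhi$.

Suppose that $q$ is transcendental. The space $\CN^{\La'}_{\La'}(W \otimes W^\vee)$ contains the invariant vector $\sum_w w \otimes w^*$. Since $W^\vee = \oW_{1/q}$, Proposition~\ref{prop:two point}(b) and Lemma~\ref{lem:perfect} give
\[
1 \leq \dim \CN^{\La'}_{\La'}(W \otimes W^\vee) \leq \sum_\La \big(\dim \CN^\La_{\La'}(W)\big)^2 \leq 1.
\]
So the matrix in Lemma~\ref{lem:perfect} is that of a permutation $\La \mapsto \La^+$. By Proposition~\ref{prop:two point}(a), the sum $\sum_{w,w'} \Phi_w\Phi_{w'}^* \otimes w \otimes w'^*$ is a vertex operator for $W \otimes W^\vee$. Its leading term must be a multiple of the invariant vector. Hence $\Phi\Phi^*$ is a scalar, and so is $\oPhi\oPhi^*$ by the same argument.

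For arbitrary $q_0 \in (0,1)$, choose the leading term of $\Phi$ over $\BQ(q)$ so that it is regular and nonzero at $q_0$. By the continuity in Proposition~\ref{prop:two point}(a), $\Phi\Phi^*$ and $\oPhi\oPhi^*$ are still scalars at $q_0$. This proves unitarity. Finally, let $\Phi' : V(\La_1) \rightarrow \hV(\La^+) \otimes W$ be another nonzero vertex operator at $q_0$. As in the first paragraph, $\Phi^*\Phi'$ is a vertex operator for the trivial module. Since $\Phi$ is unitary, $\La_1 = \La$ and $\Phi'$ is a multiple of $\Phi$.
\end{proof}

\noindent We regard the unitary $\Phi$ and $\oPhi$ as defined on $\CH = \bigoplus_\La \CH_\La$. Both satisfy
\begin{equation}
\label{eqn:cuntz}
\Phi_w\Phi_{w'}^* = \delta_{ww'}, \qquad \sum_w \Phi_w^*\Phi_w = 1.
\end{equation}
Let $\Omega_\La$ be the positive multiple of $q^D|_{\CH_\La}$ with Hilbert--Schmidt norm $1$, and let $\Omega = \sum_\La \Omega_\La$. Then
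\begin{equation}
\label{eqn:omega}
\oPhi_w\Omega = \Omega\,\Phi_w^*.
\end{equation}
Indeed, \eqref{eqn:conjugate} gives this on each summand up to a positive constant. The constant is $1$, because on both sides the squared Hilbert--Schmidt norms sum to $1$ over $w$.

\subsection{The exchange relation}
\label{sub:exchange}

By Theorem~\ref{thm:unitary} and Proposition~\ref{prop:two point}(b),
\begin{equation}
\label{eqn:one}
\sum_{\La'} \dim \CN^\La_{\La'}(M \otimes N_\zeta) \leq 1 \qquad \text{for } M,N \in \CP, \quad 0<|\zeta|<\beta_{MN}.
\end{equation}
Let $M$ and $N$ be perfect, and let $|\zeta_1| = |\zeta_2| = 1$. For all but finitely many ratios $\zeta_1/\zeta_2$, the unitary modules $M_{\zeta_1} \otimes N_{\zeta_2}$ and $N_{\zeta_2} \otimes M_{\zeta_1}$ are simple and isomorphic. The isomorphism $\cR(\zeta_1/\zeta_2)$ that preserves the vectors of top weight is then unitary. Being rational, it is regular and unitary on the whole unit circle. By \eqref{eqn:one},
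\begin{equation}
\label{eqn:exchange}
\cR(\zeta_1/\zeta_2)\,\Phi^M(\zeta_1)\Phi^N(\zeta_2) \doteq \Phi^N(\zeta_2)\Phi^M(\zeta_1),
\end{equation}
where $\doteq$ means equality up to a phase on each $\CH_\La$. Take $M=N=W$ and $\zeta_1=\zeta_2$. Since $\Phi$ is surjective, $\cR(1)$ is a scalar, and so $\cR(1) = 1$. Therefore
\begin{equation}
\label{eqn:expansion}
\cR(e^{i\theta}) = 1 - i\theta h + O(\theta^2), \qquad h = h^*.
\end{equation}

\subsection{A Schur lemma}
\label{sub:schur}

We now recover the action of $\UU$ from the vertex operators, in the spirit of Miki's construction of $L$-operators \cite{Mi}. Let $\CS_\xi(\La)$ be the space of homomorphisms $V(\La) \otimes W_\xi \rightarrow \hV(\La) \otimes W_{1/\xi}$. By compressing them to $v_\La \otimes W$, we identify it with
\[
\CN^\La_\La(W_{1/\xi} \otimes \oW_{\xi/q}) \subset \End(W).
\]
This subspace is cut out by linear equations with coefficients in $\BC[\xi^{\pm 1}]$. The matrix coefficients of a homomorphism are linear functions of the same kind. We will use twice the following fact:

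\medskip

\noindent $(\star)$ \emph{A system of homogeneous linear equations on $\End(W)$ with coefficients in $\BC[\xi^{\pm 1}]$ that has a nonzero solution for infinitely many $\xi$ has one for every $\xi \neq 0$.}

\medskip

\noindent For $0<\xi \leq 1$, Proposition~\ref{prop:two point}(a) provides the nonzero element
\[
B_\xi = (\xi^{-D} \otimes 1)\,\Phi\,\xi^{2D}\,\Phi^*\,(\xi^{-D} \otimes 1) \in \CS_\xi(\La).
\]
Now let $\xi_0 = q^{-\ell/h^\vee}$. The universal $R$-matrix acts on $V(\La) \otimes W$ by finite sums, and its Cartan factor shifts the spectral parameter by $q^{\ell/h^\vee}$. It gives an isomorphism
\[
L : V(\La) \otimes W_{\xi_0} \rightarrow W \otimes V(\La).
\]
The target is unitary, so $L^*L \in \CS_{\xi_0}(\La)$. By Lemma~\ref{lem:kz}(a), we have $\CS_{\xi_0}(\La) \cong \CN_\La^\La(\oW \otimes W_{1/q})$. Thus \eqref{eqn:one} gives
\begin{equation}
\label{eqn:span}
\CS_{\xi_0}(\La) = \BC \cdot L^*L.
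\end{equation}
If $w$ has weight $\nu$, then $L(v_\La \otimes w) = l_\nu \, w \otimes v_\La$ for a scalar $l_\nu \neq 0$. Applying $e_i$ gives
\begin{equation}
\label{eqn:ratio}
l_{\nu+\alpha_i}/l_\nu = \xi_0^{-d_i}q^{-(\alpha_i,\La)} \qquad \text{whenever } e_iw \neq 0.
\end{equation}
So the line $\CS_{\xi_0}(\La) \subset \End(W)$, which is spanned by $\operatorname{diag}(|l_\nu|^2)$, determines $\La$.

\begin{proposition}
\label{prop:schur}
Let $A$ be a bounded operator on $\CH_\La$. If $\Phi(\zeta)^*(A \otimes 1)\Phi(\zeta)$ is the same for all $|\zeta|=1$, then $A$ is a scalar.
\end{proposition}

\begin{proof}
First let $A$ be self-adjoint and preserve all the affine weight spaces. The hypothesis then says that $\Phi^*(A \otimes 1)\Phi$ commutes with $D$. So $A \otimes 1$ commutes with every $B_\xi$. By $(\star)$ and \eqref{eqn:span}, it commutes with $L^*L$.

Identify the source and target of $L$ by the flip. Then $L$ preserves the finite-dimensional space on which $D \leq n$. There it is triangular with respect to $D$, and its diagonal part is invertible and commutes with $u = e^{itA} \otimes 1$. Hence $uLu^{-1}L^{-1}$ is unipotent. It is also unitary, since $u$ commutes with $L^*L$. So it equals $1$. Looking at the term $\Theta_{\alpha_i}$ of $L$, we see that $A$ commutes with $e_i$. Taking adjoints, it commutes with $f_i$. Thus $A$ is a scalar.

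In general, the operators that satisfy the hypothesis form a von Neumann algebra. It is stable under conjugation by $\zeta^D$ and by the compact torus that measures weights modulo $\delta$. We may therefore assume that $A \neq 0$ shifts all affine weights by the same amount. Then $A^*A$ and $AA^*$ are scalars, so $A$ is invertible. The weights of $V(\La)$ have a highest element, so the shift is zero. The first case now applies to the real and imaginary parts of $A$.
\end{proof}

\section{The spin chain}
\label{sec:chain}

\noindent We now apply the previous Section to the infinite chain.
\begin{itemize}[leftmargin=*]
\item In Subsections~\ref{sub:states}--\ref{sub:hamiltonian}, we construct the space of states, diagonalize the transfer matrices and identify the Hamiltonian.
\item In Subsections~\ref{sub:vacuum}--\ref{sub:proofs}, we find its kernel and prove Theorems~\ref{thm:main} and \ref{thm:gap}.
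\item In Subsection~\ref{sub:particles}, we prove Theorem~\ref{thm:particles}.
\end{itemize}

\subsection{The space of states}
\label{sub:states}

Let $\CF_\La = \CH_\La \otimes \CH_\La^*$ be the space of Hilbert--Schmidt operators on $\CH_\La$, and let $\CF = \bigoplus_\La \CF_\La$. Call a vector of $\CF$ \emph{finite} if it is a finite sum of operators $|v\rangle\langle v'|$ with $v,v' \in V(\La)$. Let $\CB$ be the algebra of bounded operators on $\CH$ that preserve each $\CH_\La$. For $|\zeta|=1$, it has the injective unital $*$-endomorphisms
\[
\CE_\zeta(B) = \sum_w \Phi_w(\zeta)^*B\,\Phi_w(\zeta), \qquad \bar{\CE}(B) = \sum_w \oPhi_w^*B\,\oPhi_w.
\]
We define a representation $\pi$ of $\CA$ on $\CF$ by letting the matrix unit $E_{ab}$ act
\begin{itemize}[leftmargin=*]
\item at the site $-n \leq 0$, by left multiplication with $\CE_1^n(\Phi_a^*\Phi_b)$;
\item at the site $n+1 \geq 1$, by right multiplication with $\bar{\CE}^n(\oPhi_b^*\oPhi_a)$.
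\end{itemize}
The relations of $\CA$ follow from \eqref{eqn:cuntz}, and the first rule is the action in Conjecture~\ref{conj:main}(a). For $|\zeta|=1$, define the \emph{boost} and the \emph{transfer matrix} by
\[
U_\zeta X = \zeta^DX\zeta^{-D}, \qquad T(\zeta)X = \sum_w \Phi_w(\zeta)\,X\,\oPhi_w(\zeta),
\]
and put $T = T(1)$. Then $T(\zeta) = U_\zeta TU_\zeta^{-1}$. By \eqref{eqn:cuntz} and \eqref{eqn:omega}, these operators are unitary and satisfy
\begin{equation}
\label{eqn:covariance}
\begin{gathered}
T(\zeta)\Omega_\La = \Omega_{\La^+}, \\
T(\zeta)\big(\CE_\zeta(B)X\big) = B \cdot T(\zeta)X, \qquad T(XB) = (TX)\,\bar{\CE}(B).
\end{gathered}
\end{equation}
We also have $T(\Phi_a^*\Phi_bX) = \Phi_bX\oPhi_a = (TX)\oPhi_b^*\oPhi_a$. Hence conjugation by $T$ shifts the chain one site to the right. It follows that
\[
\omega_\La(A) = \langle \Omega_\La,\pi(A)\Omega_\La \rangle
\]
is a periodic state of $\CA$ that satisfies \eqref{eqn:trace}.

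\subsection{Transfer matrices}
\label{sub:transfer}

By \eqref{eqn:omega}, $T(\zeta)$ is unchanged if we multiply $\Phi(\zeta)$ by a phase on each $\CH_\La$, or change the orthonormal basis of $W$. So it only depends on the isomorphism class of $W_\zeta$, and hence on $z = \zeta^k$. The product $T(\zeta_1)T(\zeta_2)$ is built in the same way from $\Phi(\zeta_1)\Phi(\zeta_2)$. Thus \eqref{eqn:exchange} shows that all transfer matrices commute, including those attached to different perfect modules of level $\ell$.

\medskip

\noindent By the spectral theorem, we may write $\CF = L^2(\CX)$ so that all these operators act by multiplication. Say that $T(\zeta)$ is multiplication by $\tau(\zeta)$.

\begin{proposition}
\label{prop:tau}
At almost every point of $\CX$, the function $\tau$ is holomorphic for $\eta<|\zeta|<(q\eta)^{-1}$, and has modulus $1$ on the circles $|\zeta|=1$ and $|\zeta|=q^{-1}$. Its zeros between these circles satisfy
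\begin{equation}
\label{eqn:band}
\eta^{-1} \leq |\zeta| \leq \eta\,q^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $v,v' \in V(\La)$. By \eqref{eqn:decay}, the Laurent series $\Phi_w(\zeta)v$ converges in norm for $0<|\zeta|<(q\eta)^{-1}$. The covector $\langle v'|\oPhi_w(\zeta)$ is proportional to $\langle v'|(q\zeta)^D\Phi_w^*(q\zeta)^{-D}$, so it converges for $|\zeta|>\eta$. Thus, for finite $X$, the Laurent series $T(\zeta)X = \sum_n Y_n\zeta^n$ converges absolutely in $\CF$ on the stated annulus. It follows that $\sum_n Y_n(x)\zeta^n$ converges there for almost every $x \in \CX$.

Let $X$ run over a countable orthonormal basis of finite vectors. At almost every $x$, some $X(x)$ is nonzero. The holomorphic function $X(x)^{-1}\sum_n Y_n(x)\zeta^n$ agrees with $\tau$ on a fixed countable dense subset of the unit circle, so it does not depend on $X$. We take it as the definition of $\tau$. Then
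\[
T(\zeta)X = \tau(\zeta)X \qquad \text{for all finite } X \text{ and } \eta<|\zeta|<(q\eta)^{-1}.
\]
By \eqref{eqn:omega}, we have $T(q^{-1})X = \sum_w \oPhi_w^*X\Phi_w^*$, which is an isometry by \eqref{eqn:cuntz}. Conjugating by boosts, we see that $T(\zeta)$ is an isometry whenever $|\zeta| = q^{-1}$. Hence $|\tau|=1$ on both circles.

By the Schwarz reflection principle, the mirror image of a zero in either circle is a pole. There are no poles for $\eta<|\zeta|<(q\eta)^{-1}$, which gives \eqref{eqn:band}.
\end{proof}

\subsection{The Hamiltonian}
\label{sub:hamiltonian}

Let $H$ be multiplication by $-\tau'(1)/\tau(1)$. This number is real, and equals the radial derivative of $-\log|\tau|$ at $\zeta=1$.

\medskip

\noindent Regard $\tau$ as a function of $z = \zeta^k$ on the annulus $1 \leq |z| \leq e^\lambda$, where $\lambda = k\gamma$. Let $z_a = e^{y_a+i\theta_a}$ be its finitely many zeros there, with multiplicity. Then $-\log|\tau|$ is the sum of the Green functions of the annulus with poles at the $z_a$. The normal derivative of a Green function is the Poisson kernel, so
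\begin{equation}
\label{eqn:energy}
H = k\sum_a \epsilon(y_a,\theta_a),
\end{equation}
where
\begin{equation}
\label{eqn:poisson}
\epsilon(y,\theta) = \sum_{n \in \BZ} \frac {\sinh n(\lambda-y)}{\sinh n\lambda}\,e^{in\theta} = \frac {\pi}{\lambda} \sum_{n \in \BZ} \frac {\sin \frac {\pi y}{\lambda}}{\cosh \frac {\pi(\theta+2\pi n)}{\lambda} - \cos \frac {\pi y}{\lambda}} > 0.
\end{equation}
If $\tau$ has no zeros, then it is constant and $H=0$. Otherwise, its winding number on $|z|=1$ is $-\sum_a (1-y_a/\lambda)$, as one sees by averaging the normal derivative. This is an integer, so there are at least two zeros. By \eqref{eqn:band}, each of them satisfies $\sin \frac {\pi y_a}{\lambda} \geq \sin \frac {\pi}{c_rh^\vee}$. Keeping one term with $|\theta+2\pi n| \leq \pi$ in \eqref{eqn:poisson}, we obtain the following.

\begin{proposition}
\label{prop:gap}
The kernel $\CF_0$ of $H$ is the subspace on which $\tau$ is constant. On its orthogonal complement, $H$ is bounded below by \eqref{eqn:gap}.
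\end{proposition}

\noindent Next we check that $H$ is the Hamiltonian of the chain.

\begin{proposition}
\label{prop:dynamics}
We have $e^{itH}\pi(A)e^{-itH} = \pi(\alpha_t(A))$ for all $A \in \CA$. Moreover, Conjecture~\ref{conj:main}\emph{(b)} holds.
\end{proposition}

\begin{proof}
Write $\Phi(\zeta_1,\dots,\zeta_n) = \Phi(\zeta_1) \cdots \Phi(\zeta_n) : \CH \rightarrow \CH \otimes W^{\otimes n}$, and let $\zeta = e^{i\theta}$. If $B \in \End(W^{\otimes n})$ acts trivially on the first $j$ factors, then its conjugate by $\Phi(\zeta_1,\dots,\zeta_n)$ does not depend on $\zeta_1,\dots,\zeta_j$.

Let $A$ act on the $n$ sites $1-n,\dots,0$, and trivially on the first of them. By \eqref{eqn:covariance}, the operator $T(\zeta)^{-1}\pi(A)T(\zeta)$ is left multiplication by
\[
\Phi(1,\dots,1,\zeta)^*\,(A \otimes 1)\,\Phi(1,\dots,1,\zeta).
\]
By \eqref{eqn:exchange}, we have $\Phi(1,\dots,1,\zeta) \doteq G\,\Phi(\zeta,1,\dots,1)$ with $G = \cR_{n,n+1}(\zeta) \cdots \cR_{12}(\zeta)$. By \eqref{eqn:expansion}, we have $G^*(A \otimes 1)G = A \otimes 1+\theta\,\partial A+O(\theta^2)$, and the first two terms act trivially on the first factor. So the unitary $V_\theta = T(\zeta)T^{-1}$ satisfies
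\[
V_\theta^{-1}\pi(A)V_\theta = \pi(A+\theta\,\partial A)+O(\theta^2)
\]
in norm. Since $V_\theta$ commutes with the shift $T$, this holds for all local $A$.

Fix $\eta<x<1$, and let $\CX_c \subset \CX$ be the set where $|\tau| \leq c$ on $x \leq |\zeta| \leq x^{-1}$. The spaces $L^2(\CX_c)$ are stable under $e^{itH}$ and have dense union. On each of them, $H$ is bounded and $V_\theta = 1-i\theta H+O(\theta^2)$. For $X,Y \in L^2(\CX_c)$, the function
\[
F_A(t) = \langle X,e^{itH}\pi(A)e^{-itH}Y\rangle
\]
therefore satisfies $F_A' = F_{\partial A}$. The series $\sum_n t^n\partial^nA/n!$ converges absolutely to $\alpha_t(A)$ for $|t|$ below a bound independent of $A$ \cite[Theorem 6.2.4]{BR}. Taylor's formula gives the first claim for such $t$ and local $A$. Density and the group law give it in general.

For the second claim, take $A$ as in the second paragraph, acting on the last $n$ of $2n$ factors. Then $\zeta^DA\zeta^{-D}$ is the conjugate of $A$ by
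\[
\Phi(1,\dots,1,\zeta,\dots,\zeta) \doteq G'\,\Phi(\zeta,\dots,\zeta,1,\dots,1),
\]
where each value occurs $n$ times. Here $G'$ is a product of $n^2$ matrices, in which $\cR_{j,j+1}(\zeta)$ occurs $\min(j,2n-j)$ times. The same expansion gives
\[
\zeta^DA\zeta^{-D} = A+i\theta\sum_{j \geq 1} j\,[h_{-j,1-j},A]+O(\theta^2). \qedhere
\]
\end{proof}

\subsection{The vacuum}
\label{sub:vacuum}

It remains to exclude other vectors of zero energy.

\begin{proposition}
\label{prop:vacuum}
The space $\CF_0$ is spanned by the vectors $\Omega_\La$.
\end{proposition}

\begin{proof}
These vectors lie in $\CF_0$ by \eqref{eqn:covariance}. For $j \in \BZ$, consider
\[
\CK_j = \Big\{B\Omega \ \Big| \ B \in \CB, \ \|B\| \leq 1, \ \zeta^DB\zeta^{-D} = \zeta^jB \text{ for all } |\zeta|=1\Big\} \subset \CF.
\]
This set is compact. Indeed, it is closed, the operators $B\Omega(P_0+\dots+P_n)$ lie in a bounded subset of a finite-dimensional space, and they converge to $B\Omega$ uniformly in $B$. The sets $\CK_j$ span a dense subspace of $\CF$. So it suffices to show that the projection $X$ to $\CF_0$ of any $Y \in \CK_j$ is a combination of the $\Omega_\La$.

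Consider the average
\[
Q = \frac 1{2\pi}\int_0^{2\pi} T(e^{i\theta})^{-1}d\theta.
\]
It commutes with boosts, and $T(\zeta)^{-1}(B\Omega) = \CE_\zeta(B)\Omega$ by \eqref{eqn:covariance}. So $Q$ preserves $\CK_j$. It is also multiplication by the mean of $\bar{\tau}$ over the unit circle, which has modulus less than $1$ unless $\tau$ is constant. By dominated convergence,
\[
\|Q^nY-T^{-n}X\| \rightarrow 0.
\]
Hence the orbit $\{T^{-n}X\}_{n \geq 0}$ is precompact. Since $T$ is unitary, $T^{-n}X \rightarrow X$ along some sequence $n \rightarrow \infty$. Therefore $X \in \CK_j$, say $X = B\Omega$.

As $X \in \CF_0$, the vector $T(\zeta)^{-1}X = \CE_\zeta(B)\Omega$ does not depend on $\zeta$. Neither does $\CE_\zeta(B)$, because $\Omega$ has dense range. By Proposition~\ref{prop:schur}, $B$ is a scalar on each $\CH_\La$.
\end{proof}

\begin{proposition}
\label{prop:irreducible}
The algebra $\CA_{\leq 0}$ acts irreducibly on $\CH_\La$, and $\CA$ acts irreducibly on $\CF_\La$.
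\end{proposition}

\begin{proof}
For $B \in \CB$, decompose $B\Omega = \sum_j X_j$ with $U_\zeta X_j = \zeta^jX_j$. Then
\[
\sum_j \|X_j\|^2 = \|B\Omega\|^2, \qquad \sum_j q^{2j}\|X_j\|^2 = \|\Omega B\|^2.
\]
So $U_\zeta(B\Omega) = \sum_j \zeta^jX_j$ is continuous for $q \leq |\zeta| \leq 1$, holomorphic inside, and bounded by $2\|B\|\|\Omega\|$.

Suppose $B$ commutes with $\CA_{\leq 0}$, and let $X = B\Omega$. Since $B$ commutes with the last $n$ sites, we have $B = \CE_1^n(B_n)$ with $\|B_n\| = \|B\|$. Thus $T^nX = B_n\Omega$, and for $|\zeta|=1$ we get
\[
U_\zeta(B_n\Omega) = \tau(\zeta)^n\,U_\zeta X.
\]
Take $\eta<x<1$ and $\CX_c$ as in the proof of Proposition~\ref{prop:dynamics}, and note that $q<\eta$. After restriction to any $\CX_c$, both sides are continuous for $x \leq |\zeta| \leq 1$ and holomorphic inside. So they also agree at $\zeta = x$, and $\|\tau(x)^nU_xX\|$ is bounded in $n$. But
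\[
|\tau(x)| = |\tau(1/x)|^{-1} > 1
\]
unless $\tau$ is constant, by the maximum principle. Hence $U_xX \in \CF_0$. By Proposition~\ref{prop:vacuum}, $B$ is a scalar on each $\CH_\La$.

Similarly, suppose that right multiplication by $B$ commutes with the sites $n \geq 1$. Then $B = \bar{\CE}^n(B_n)$ and $T^{-n}(\Omega B) = \Omega B_n$. The same argument on $1 \leq |\zeta| \leq 1/x$ bounds $\|\tau(1/x)^{-n}U_{1/x}(\Omega B)\|$, and again $B$ is a scalar on each $\CH_\La$. So the two halves of the chain act irreducibly on the two factors of $\CF_\La$.
\end{proof}

\subsection{The main theorems}
\label{sub:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:gap}]
Part (a) of Conjecture~\ref{conj:main} follows from Theorem~\ref{thm:unitary} and Proposition~\ref{prop:irreducible}, and part (b) is in Proposition~\ref{prop:dynamics}. By Proposition~\ref{prop:irreducible}, the state $\omega_\La$ is pure, with GNS space $\CF_\La$. The group $e^{itH}$ implements $\alpha_t$ and fixes $\Omega_\La$. So it preserves $\CF_\La$, and $H$ restricts to the GNS Hamiltonian. Propositions~\ref{prop:gap} and \ref{prop:vacuum} now show that $\omega_\La$ is a ground state, and they prove Theorem~\ref{thm:gap}.

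Finally, suppose $\omega_{\La_1} = \omega_{\La_2}$. By translation, $\omega_{\La_1^+} = \omega_{\La_2^+}$. The irreducible $\CA_{\leq 0}$-modules $\CH_{\La_1}$ and $\CH_{\La_2}$ share a normal state, so there is a unitary isomorphism $u$ between them. It has the form $u = \Phi^*(u' \otimes 1)\Phi$, for a unitary isomorphism of $\CA_{\leq 0}$-modules $u' : \CH_{\La_1^+} \rightarrow \CH_{\La_2^+}$. Both $u$ and $u'$ match the density matrices, so they intertwine $D$. Hence the two operators $B_\xi$ have the same compression, and
\[
\CS_\xi(\La_1^+) \cap \CS_\xi(\La_2^+) \neq 0 \qquad \text{for } 0<\xi \leq 1.
\]
By $(\star)$, this also holds at $\xi_0$. Then \eqref{eqn:span} and \eqref{eqn:ratio} give $\La_1^+ = \La_2^+$, so $\La_1 = \La_2$.
\end{proof}

\subsection{Particles and folding}
\label{sub:particles}

Assume the hypotheses of Theorem~\ref{thm:particles}, so that all $c_j = 1$ and $\eta^k = p$. For $j \in X_N$, let $W^j(z)$ be the Kirillov--Reshetikhin module with highest loop weight
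\[
Y_{j,zp^{1-\ell}}\,Y_{j,zp^{3-\ell}} \cdots Y_{j,zp^{\ell-1}},
\]
folded as in \cite{NW} if $m>1$. We use the convention in which twisting by $\zeta$ multiplies $z$ by $\zeta^k$. The $T$-system \cite{H1, Na} states that $W^j(zp) \otimes W^j(z/p)$ has length two, and that the composition factor which does not contain the top weight is
\[
S^j(z) = \bigotimes_{i \text{ adjacent to } j} W^i(z).
\]
The same holds in twisted types, by \cite{H2} or by the folding theorem of \cite{NW}.

\medskip

\noindent Each $W^j(z)$ is a twist of a perfect module. So it is unitary on some circle $|z| = x_j$, and $W^j(z)^\dagger = W^j(x_j^2/\bar{z})$. Applying $\dagger$ to the $T$-system shows that $S^j(z)^\dagger \cong S^j(z)$ on this circle. Hence adjacent nodes have the same $x_j$. After rescaling $z$, we may assume that all $x_j=1$ and that $W = W^r(1)$. Let $\tau_j(z)$ be the eigenvalue of the transfer matrix of $W^j(z)$. By reflection, it extends to a meromorphic function on $\BC^*$.

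\begin{lemma}
\label{lem:functional}
At almost every point of $\CX$, the ratio of $\tau_j(zp)\tau_j(z/p)$ to the product of the $\tau_i(z)$ over the nodes $i$ adjacent to $j$ does not depend on $z$.
\end{lemma}

\begin{proof}
Put $N = S^j(1)$. The duality $\dagger$ fixes $N$ and exchanges the two tensor products of $W^j(p)$ and $W^j(1/p)$. So $N$ is a submodule of one of them, say $M$, and a quotient of $M^\dagger$. Then $\bar{N}$ is a submodule of the conjugate of $M^\dagger$. By \eqref{eqn:one}, each $V(\La)$ is the source of at most one vertex operator for $M$, and of at most one for $\bar{N}$, up to scalars.

Composition gives vertex operators $\Phi^M,\oPhi^M$ for $M,\bar{M}$, by Proposition~\ref{prop:two point}. It also gives unitary ones $\Phi^N,\oPhi^N$ for $N,\bar{N}$. By uniqueness, $\Phi^M$ is a multiple of $\Phi^N$, and the projection of $\oPhi^M$ to $\bar{N}$ is a multiple of $\oPhi^N$. So for finite $X \in \CF_\La$, we have the equality of matrices
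\begin{equation}
\label{eqn:fused}
\sum_w \Phi^M_wX\oPhi^M_w = C_\La \sum_w \Phi^N_wX\oPhi^N_w
\end{equation}
with a constant $C_\La$.

Conjugate \eqref{eqn:fused} by $\zeta^D$ with $1<|\zeta|<q^{-1}$, and put $z = \zeta^k$. The right side becomes $C_\La \prod_i \tau_i(z)X$, by continuation from the unit circle, since $|\tau_i| \leq 1$ on this annulus. Both $\zeta\eta$ and $\zeta/\eta$ lie in the annulus of Proposition~\ref{prop:tau}. So finite vectors lie in the domains of the operators $\tau_j(zp^{\pm 1})$ and of their adjoints. Inserting an orthonormal basis of finite vectors between the two, we see that the left side becomes the matrix of $\tau_j(zp)\tau_j(z/p)X$. Hence
\[
\int_{\CX} \bar{Y} \cdot \Big(\tau_j(zp)\tau_j(z/p) - C_\La \prod_i \tau_i(z)\Big)X = 0
\]
for all finite $Y$. For $|\zeta|$ close to $1$ we have $|\tau_j(z/p)| \leq 1$, because $h^\vee \geq 2$. The function paired with $Y$ then lies in $\CF$, so it vanishes. The lemma follows by analytic continuation.
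\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:particles}]
Fix $\theta$, and for $u \in \BR$ let $\nu_j(u)$ be the order of $\tau_j$ at $e^{i\theta}p^{-u}$. By reflection, $\nu_j$ is odd and has period $2h^\vee$. By Proposition~\ref{prop:tau}, it vanishes for $|u|<1$, and $\nu_j(1) \geq 0$. Lemma~\ref{lem:functional} gives
\[
\nu_j(u+1)+\nu_j(u-1) = \sum_{i \text{ adjacent to } j} \nu_i(u).
\]
Every coset of $\BZ$ other than $\BZ$ has two consecutive points in $(-1,1)$. So the $\nu_j$ vanish outside $\BZ$. On $\BZ$, the recursion says that
\[
\sum_j \widetilde{C}_{rj}(x)\,\nu_j(1) = \sum_{u \geq 1} \nu_r(u)x^u = \sum_{0<u<h^\vee} \nu_r(u)\,\frac {x^u-x^{2h^\vee-u}}{1-x^{2h^\vee}}.
\]
Set $x = p^{|n|}$, taking the limit when $n=0$, and compare with \eqref{eqn:energy} and \eqref{eqn:poisson}. The zeros of $\tau_r$ with argument $\theta$ contribute $\sum_j \nu_j(1)E_j(\theta)$ to $H$. Only finitely many $\theta$ contribute. The last claim of the theorem holds because folding identifies $W^j(z)$ with $W^{\sigma(j)}(e^{2\pi i/m}z)$.
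\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:kz}}

Let $\phi = \La+\La'+2\rho$. Since $q^{(\phi,\delta)} = \kappa^k$, there is an operator $g$ on $N$, acting on weight spaces by powers of $q$, such that
\[
g\,e_i\,g^{-1} = \kappa^{d_i}q^{-(\alpha_i,\phi)}e_i \qquad \text{for all } i.
\]

\subsection*{\emph{Part (a)}}

We show that $u \otimes u' \mapsto gu' \otimes u$ is the required isomorphism. Fix $i$, and put $K = \langle \alpha_i^\vee,\La'\rangle+1$ and $K' = \langle \alpha_i^\vee,\La\rangle+1$. Let $u \in M$ and $u' \in N$ have $\alpha_i^\vee$-weights $\mu$ and $\nu$, with $\mu+\nu = K'-K$. In $M \otimes N$ and $N_\kappa \otimes M$ respectively,
\begin{align*}
e_i^{(K)}(u \otimes u') &= \sum_{a+b=K} q_i^{-ab-a\nu}\, e_i^{(a)}u \otimes e_i^{(b)}u', \\
e_i^{(K)}(gu' \otimes u) &= \sum_{a+b=K} q_i^{-ab-b\mu+b(K+K')}\, g\,e_i^{(b)}u' \otimes e_i^{(a)}u.
\end{align*}
The ratio of the coefficients is $q_i^{K(\nu+2b)}$, which only depends on the weight of $e_i^{(b)}u'$. So the two maps differ by an invertible operator on the target, and have the same kernel. \qed

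\subsection*{\emph{Part (b)}}

We follow \cite{FR}. Treat $\zeta$ as a variable, and grade $N[\zeta^{\pm 1}]$ by affine weights $\mu$ so that $(\rho,\mu)$ is the exponent of $\zeta$. Write $q^\psi$ for the operator $q^{(\psi,\text{weight})}$. Up to a constant, $q^{-\phi}$ sends $u'(\zeta)$ to $g\,u'(\zeta/\kappa)$. Below, $\propto$ means equality up to a fixed power of $q$.

The vector $y = \Phi^2(\zeta)v_\La$ is singular, of a weight that we take as our lift of $\La$. Let $\chi$ be the corresponding character of $\UU^{\geq 0}$. For $x \in \UU^{\geq 0}$, we have
\[
(x \otimes 1)\,y = \sum \chi(x_{(1)})\,\big(1 \otimes S^{-1}(x_{(2)})\big)\,y.
\]
Write $\CR = \sum a \otimes b$. Drinfeld's element $\sum S(b)a$ implements $S^2$, so it acts on $V(\La_1)$ as $q^{-2\rho}$ times a power of $q$. We apply the previous formula to $x=a$. Using $(\Delta \otimes 1)\CR = \CR_{13}\CR_{23}$, $(\chi \otimes 1)\CR = q^{-\La}$ and $(S \otimes S)\CR = \CR$, we get
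\[
(q^{-2\rho} \otimes 1)\,y \ \propto \ \sum \big(S(b)q^\La \otimes S^{-1}(a)\big)\,y = (1 \otimes q^{2\rho})\,\CR_{21}\,(q^\La \otimes q^{-2\rho})\,y.
\]
Since $y$ has a fixed total weight, this says that
\[
y \ \propto \ \CR_{21}\,(1 \otimes q^{-\La-2\rho})\,y.
\]
Now apply the map $\langle v_{\La'}|\Phi^1 : V(\La_1) \rightarrow M$, which sends $y$ to $\Psi$. By $(1 \otimes \Delta)\CR = \CR_{13}\CR_{12}$, moving this map past $\CR_{21}$ replaces the latter with $R_{MN}(\zeta)(1 \otimes q^{-\La'})$. Therefore
\[
\Psi(\zeta) \ \propto \ R_{MN}(\zeta)(1 \otimes q^{-\phi})\Psi(\zeta) \ \propto \ R_{MN}(\zeta)(1 \otimes g)\Psi(\zeta/\kappa).
\]
We absorb the constant into $g$. \qed

\end{document}
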